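\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\Preper{\mathrm{Preper}}
\newcommand\<{\langle}
\renewcommand\>{\rangle}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Explicit bounds for common preperiodic points]{Explicit bounds for common preperiodic points of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two complex polynomials of degree $d\geq 2$ either have the same preperiodic points or share at most $10^7d^6$ of them. For two distinct members of the family $z^2+c$ we obtain the bound $959$, in place of the bound $10^{103}$ of DeMarco, Krieger, and Ye. The existence of a bound in each degree was recently proved by Gong and Yap, by a method that gives no value for it. Our proof applies the product formula to the leading coefficient of a difference of iterates, and it estimates this coefficient at each place by potential theory.
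\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\C[z]$ have degree at least $2$, and write $\Preper(f)$ for the set of points of the Riemann sphere with finite forward orbit under $f$. Baker and DeMarco showed that two such sets either coincide or have finite intersection \cite{BD}. For the family $f_c(z)=z^2+c$, DeMarco, Krieger, and Ye proved that the intersection has at most $10^{103}$ elements when the parameters are distinct \cite{DKY}. It is now known that some uniform bound exists in every degree \cite{GY, JY}. This article concerns the size of that bound. We prove that it grows polynomially with the degree:

\begin{theorem}\label{main}
Let $d\geq 2$, and let $f,g\in\C[z]$ satisfy $\Preper(f)\neq\Preper(g)$. If $f$ and $g$ have degree $d$, then
$$|\Preper(f)\cap\Preper(g)|\leq 10^7d^6.$$
If their degrees lie between $2$ and $d$ and are allowed to differ, then the same holds with the bound $10^8d^{55}$.
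\end{theorem}

In the quadratic family, a finer version of the argument gives a three-digit bound:

\begin{theorem}\label{quadratic}
For all $c_1\neq c_2$ in $\C$, we have
$$|\Preper(f_{c_1})\cap\Preper(f_{c_2})|\leq 959.$$
If $c_1$ or $c_2$ is transcendental, then $959$ may be replaced by $17$.
\end{theorem}

\begin{remark}
For every $d$, Doyle and Hyde construct two polynomials of degree $d$ with finitely many, but more than $d^2$, common preperiodic points \cite{DH}. The optimal exponent in the first bound of Theorem \ref{main} therefore lies between $2$ and $6$. We do not determine it. The exponent $55$ has not been optimized.
\end{remark}

\begin{remark}
The maps $f_{-21/16}$ and $f_{-29/16}$ share at least $27$ preperiodic points \cite{DKY, DH}. Theorem \ref{quadratic} shows that only algebraic parameters could do better. Whether $27$ is the optimal bound remains open.
\end{remark}

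\subsection{Motivation and background}
It was conjectured in \cite{DKY} that a uniform bound holds for all pairs of rational maps of a given degree with different sets of preperiodic points. Mavraki and Schmidt treated one-parameter families of pairs \cite{MS}, and DeMarco and Mavraki treated a Zariski open set of pairs \cite{DM1}. In 2026, Gong and Yap proved the conjecture for polynomials, of equal or unequal degrees \cite{GY}. Ji and Yap then proved it for rational maps \cite{JY}; see also \cite{DM2}.

The proofs in \cite{GY} and \cite{JY} are by contradiction. They pass to a limit along an ultrafilter and apply a non-archimedean rigidity theorem, so they do not estimate the bound. To our knowledge, $10^{103}$ has remained the best value for the family $z^2+c$, and no explicit bound was known for all pairs of polynomials in any one degree. Our proof is independent of these works. It relies on the totally invariant point at $\infty$, and it does not apply to general rational maps.

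\subsection{Further results and proof strategy}
As in \cite{DKY}, we first treat algebraic coefficients and bound an energy pairing from both sides. Let $f$ and $g$ have degrees $d_f,d_g\geq 2$ and coefficients in a number field $K$. For a place $v$ of $K$, put $r_v=[K_v:\Q_v]/[K:\Q]$. Let
$$\lambda_{f,v}(z)=\lim_{m\to\infty}d_f^{-m}\log^+|f^m(z)|_v$$
be the escape rate, and let $\mu_{f,v}$ be its Laplacian on the Berkovich line over $\C_v$. The energy pairing is
$$\<f,g\>=\sum_v r_v\int\lambda_{g,v}\,d\mu_{f,v}.$$
Let $\tau_{f,v}$ be the least $t\geq0$ for which $\{\lambda_{f,v}\leq t\}$ is connected. We measure the size of the pair by
$$H(f,g)=\sum_v r_v\max\{\tau_{f,v},\tau_{g,v}\}.$$
For the maps $f_{c_1}$ and $f_{c_2}$, this is half the Weil height of $(c_1,c_2)$, up to a bounded error.

One more invariant is needed, and it makes sense over $\C$. Let $\Phi_f(z)=z+O(1)$ be the B\"ottcher series of $f$ at $\infty$, scaled to be monic, so that $\Phi_f\circ f$ is a constant multiple of $\Phi_f^{d_f}$. Write
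\begin{equation}\label{contact}
\Phi_f/\Phi_g=1+bz^{-k}+O(z^{-k-1}),\qquad b\neq0.
\end{equation}
We call $k=k(f,g)$ the \emph{order of contact}, and put $k=\infty$ if $\Phi_f=\Phi_g$. If $D=d_f^m$, then any monic polynomial $P$ which is an affine function of $f^m$ satisfies
\begin{equation}\label{root}
P=\Phi_f^D\,(1+O(z^{-D})).
\end{equation}
In particular, when $d_f=d_g=d$, we have $k<d$ unless $g=A\circ f$ for an affine map $A$.

\begin{theorem}\label{lower}
If $f,g\in\Qbar[z]$ have degree $d\geq2$ and order of contact $k<d$, then
$$\<f,g\>\geq\frac{H(f,g)+3}{250000\,k\,d^3}.$$
\end{theorem}

\begin{theorem}\label{upper}
If $f,g\in\Qbar[z]$ share at least $N\geq2$ preperiodic points other than $\infty$, then
$$\<f,g\>\leq\frac{L\,(H(f,g)+3)}{N-1},\qquad\text{where }\;L=\max_{h\in\{f,g\}}d_h\left(\left\lceil\frac{\log N}{\log d_h}\right\rceil+1\right).$$
\end{theorem}

Most of the work goes into Theorem \ref{lower}. We form a difference $Q$ of two monic polynomials of degree $n$, built from iterates of $f$ and of $g$. It has degree $n-k$ and leading coefficient $nb$. Where the local energy is small, $Q$ is small near the Julia set, and so $|nb|_v$ cannot be much larger than $1$. Two gains then bring this into conflict with the product formula. First, we are free to use $16n$ instead of $n$ at the archimedean places. Second, a nearly extremal polynomial of degree $n-k$ should have $(n-k)\mu_{f,v}(U)$ zeros in each component $U$ of a sublevel set of $\lambda_{f,v}$. For a disconnected Julia set these numbers are not all integers, and this saves a multiple of $\tau_{f,v}$.

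\subsection{Comparison with earlier methods}
The two-sided estimate of $\<f,g\>$, the use of the product formula on a quantity that separates the two maps, and the specialization from $\C$ to $\Qbar$ all come from \cite{DKY}. Theorem \ref{upper} is an explicit form of a known type of estimate \cite{FRL, Fili, DKY, AY}, and we use the regularization of Favre and Rivera-Letelier to prove it. A lower bound of the shape of Theorem \ref{lower}, with an unspecified constant, is proved in \cite{GY}.

Comparing B\"ottcher coordinates is the classical way to study polynomials with a common Julia set \cite{BE}. Related comparisons, of moments of the measures and of roots of the iterates, appear in \cite{AY} and \cite{GY}. The effect of non-integral masses on extremal polynomials goes back to Widom \cite{Widom}, and Proposition \ref{leading} is a quantitative version suited to our problem. The Vandermonde estimate \eqref{digits} is Benedetto's \cite{Ben}.

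\subsection{Outline}
Section \ref{local} contains the local estimates. Theorem \ref{lower} is proved in Section \ref{lowersection} and Theorem \ref{upper} in Section \ref{QE}. We deduce Theorem \ref{main} in Section \ref{mainproof}. Section \ref{quadsection} is devoted to Theorem \ref{quadratic}.

\section{Local estimates}\label{local}

In this section we fix a place $v$ of a number field $K$ and drop it from the notation. The polynomials $f,g\in K[z]$ have degrees between $2$ and $d$. We work on the Berkovich affine line over $\C_v$, which is $\C$ when $v$ is archimedean. When $v$ is non-archimedean, $|z-w|$ denotes the Hsia kernel, and $\zeta_{x,\rho}$ is the point given by the closed disk of radius $\rho$ about $x$. See \cite{BR} for potential theory in this setting. Put $x^+=\max\{x,0\}$ and
$$\iota=\begin{cases}1&\text{if $v$ is archimedean,}\\0&\text{otherwise,}\end{cases}\qquad\quad\Lambda=\max_{1\leq e\leq d}\log\frac1{|e|},$$
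where $e$ runs over integers. Thus $\Lambda=0$ unless $v$ divides a prime $p\leq d$.

\subsection{Escape rates and their level sets}\label{levels}
After enlarging $K$, choose an affine map $A_f(z)=\alpha_fz+\beta_f$ for which $\tilde f=A_f\circ f\circ A_f^{-1}$ is monic and fixes $0$. Put $a_f=\log|\alpha_f|$. Then $\lambda_f=\lambda_{\tilde f}\circ A_f$, and $\lambda_f=\log|z|+a_f+o(1)$ near $\infty$.

For $t\geq0$, let $\mu_{f,t}$ be the Laplacian of $\max\{\lambda_f,t\}$, so that $\mu_{f,0}=\mu_f$. This is a probability measure supported in $\{\lambda_f=t\}$, and
\begin{equation}\label{potential}
\int\log|z-w|\,d\mu_{f,t}(w)=\max\{\lambda_f(z),t\}-a_f.
\end{equation}
It is the harmonic measure at $\infty$ of the domain $\{\lambda_f>t\}\cup\{\infty\}$. So, if $u$ is subharmonic on this domain and continuous on its closure, then
\begin{equation}\label{monotone}
\int u\,d\mu_{f,t'}\leq\int u\,d\mu_{f,t}\qquad\text{for }t'\geq t.
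\end{equation}

At an archimedean place, $\tau_f$ is the largest escape rate of a critical point. At a non-archimedean place, $\tau_f=\log R$, where $R$ is the maximum of $1$ and the absolute values of the roots of $\tilde f$. Indeed, $\lambda_{\tilde f}(z)=\log|z|$ for $|z|>R$, and if $R>1$ then $\zeta_{0,R}$ separates two roots of $\tilde f$, both of which have bounded orbit.

For $s>0$, the set $\{\lambda_f<s\}$ has finitely many components. Each is an open disk, topological or Berkovich, which meets the filled Julia set. There is one component if $s>\tau_f$, and there are at least two if $s\leq\tau_f$. If $B$ is one of them, then each component $U$ of $f^{-1}(B)$ is a component of $\{\lambda_f<s/d_f\}$. It maps onto $B$ with some degree $e_U$, where $\sum_Ue_U=d_f$, and
\begin{equation}\label{mass}
\mu_f(U)=e_U\,\mu_f(B)/d_f.
\end{equation}
It follows that each component $U$ of $\{\lambda_f<s\}$ satisfies
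\begin{equation}\label{denominator}
d_f^m\mu_f(U)\in\Z_{>0}\qquad\text{if }s>\tau_f/d_f^m.
\end{equation}

We will use a truncated local energy,
$$E_{f,g}(t)=\int(\lambda_g-t)^+\,d\mu_{f,t}.$$
It is non-increasing in $t$, by \eqref{monotone} applied to $(\lambda_g-\lambda_f)^+$. By \eqref{potential} and Fubini's theorem, $\int\lambda_g\,d\mu_{f,t}+a_f=\int\max\{\lambda_f,t\}\,d\mu_g+a_g$. Hence
\begin{equation}\label{Efacts}
E_{f,g}(0)+a_f=E_{g,f}(0)+a_g\qquad\text{and}\qquad E_{f,g}(t)\geq E_{f,g}(0)-t.
\end{equation}

\subsection{Distortion}
We need to know how large the sublevel sets are, and how far they extend beyond the filled Julia set.

\begin{lemma}\label{distortion}
Let $\tau\geq\tau_f$.
\begin{enumerate}
\item If $\sigma>0$, $t\geq\tau+\iota\sigma$, and $\lambda_{\tilde f}(z)\leq t$, then $\log|z|\leq t+2\iota e^{-\sigma}$.
\item If $x\in\C_v$ has bounded orbit and $m\geq1$, then $\lambda_f\leq(\tau+\iota/2)/d_f^m$ on the closed disk about $x$ of radius
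$$\exp\big(-a_f-md_f\tau-2\iota(m+1)d_f\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $f=\tilde f$, $\tau=\tau_f$, and $d=d_f$. Put $R=e^\tau$. If $v$ is non-archimedean, then (1) is clear from \S\ref{levels}. Part (2) holds because $f$ has Lipschitz constant $R^{d-1}$ on the disk $\{|z|\leq R\}=\{\lambda_f\leq\tau\}$.

Let $v$ be archimedean. The inverse $\psi(w)=w+O(1)$ of the B\"ottcher coordinate maps $\{|w|>R\}$ univalently onto $\{\lambda_f>\tau\}$, with $\lambda_f(\psi(w))=\log|w|$. For $x$ in the filled Julia set, the Koebe growth theorem \cite[Theorem 2.6]{Duren}, applied to $\zeta\mapsto R/(\psi(R/\zeta)-x)$, gives
$$|w|\,(1-R/|w|)^2\leq|\psi(w)-x|\leq|w|\,(1+R/|w|)^2.$$
The upper bound with $x=0$ proves (1).

The lower bound with $|w|=Re^{1/d}$ shows that $\lambda_f\leq\tau+1/d$ on the disk of radius $R/d^2$ about $x$. By the upper bound, $f$ maps this disk into the disk of radius $4eR^d$ about $f(x)$. The Schwarz lemma then gives $|f(z)-f(x)|\leq4ed^2R^{d-1}|z-x|$ there. Consequently $\lambda_f(f^m(z))\leq\tau+1/d$ whenever $|z-x|\leq(4ed^2R^{d-1})^{-m}R/d^2$. As $\log(4ed^2)\leq2d$, this proves (2).
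\end{proof}

\subsection{Counting components}
The next lemma is the Riemann--Hurwitz formula, with an error term for wild ramification.

\begin{lemma}\label{RH}
Let $0<t'<t$. Let $B$ be a component of $\{\lambda_f<t'\}$, and let $\hat B$ be the component of $\{\lambda_f<t\}$ containing it. Suppose that $f^{-1}(B)$ has $\nu$ components and that $f^{-1}(\hat B)$ contains $c$ critical points, counted with multiplicity. Then
$$\nu\geq d_f-c-\frac{d_f\Lambda}{t-t'}.$$
\end{lemma}

\begin{proof}
At an archimedean place, $d_f-\nu$ is the number of critical points in $f^{-1}(B)$. So let $v$ be non-archimedean. Then $B$ and $\hat B$ are open disks about a point $x\in\C_v$, of radii $r'<r$. By \eqref{potential}, $\lambda_f(\zeta_{x,\rho})$ has slope at most $1$ as a function of $\log\rho$. Therefore $\log(r/r')\geq t-t'$.

For $r'\leq\rho<r$, the preimage of the closed disk of radius $\rho$ about $x$ consists of at most $\nu$ closed disks. Let $z$ run over the $d_f$ solutions of $f(z)=x$, with multiplicity. Let $\rho_z$ be the radius of the disk containing $z$, and let $e_z$ be the degree of $f$ on it. If $f(z+w)=x+\sum_{l\geq 1} b_lw^l$, then $\rho=\max_l|b_l|\rho_z^l$, and the maximum is attained at $l=e_z$. This has two consequences. First,
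\begin{equation}\label{different}
|e_z|\,\rho/\rho_z\leq|f'|(\zeta_{z,\rho_z})\leq\rho/\rho_z.
\end{equation}
Second, $\log\rho_z$ is a continuous, piecewise linear function of $\log\rho$ with slope $1/e_z$. The sum $\sum_z1/e_z$ is the number of disks, so the function $F=\sum_z\log(\rho/\rho_z)$ has slope at least $d_f-\nu$.

Now consider the norm $W(w)=\prod_{f(y)=w}f'(y)$. It is a polynomial in $w$ whose roots are the critical values of $f$, so $\log|W|(\zeta_{x,\rho})$ has slope at most $c$. On the other hand, $|W|(\zeta_{x,\rho})=\prod_z|f'|(\zeta_{z,\rho_z})$, and \eqref{different} gives
$$F-d_f\Lambda\leq\log|W|(\zeta_{x,\rho})\leq F.$$
Comparing increments from $r'$ to $r$, we find $(d_f-\nu-c)\log(r/r')\leq d_f\Lambda$.
\end{proof}

Let $\|x\|$ be the distance from $x$ to the nearest integer. For an integer $q$, define
$$\Gamma_q(s)=\sum_U\|q\,\mu_f(U)\|\qquad\text{and}\qquad\Theta_q(f)=\sup_{s>0}\;s\min\{1,\Gamma_q(s)\},$$
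where $U$ runs over the components of $\{\lambda_f<s\}$.

\begin{prop}\label{nonintegral}
Let $k\geq1$. The inequality
\begin{equation}\label{theta}
\Theta_k(f)\geq\gamma\,\tau_f-2\Lambda/d
\end{equation}
holds
\begin{enumerate}
\item with $\gamma=1/(12d)$, if $d_f=d$ and $k<d$;
\item with $\gamma=1/(4d^{15})$, if $d_f\leq d$ and $k\leq d^3$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\tau=\tau_f$, which we may assume is positive.

(1) If $d=2$, then $k=1$ and $\Gamma_1(\tau)=1$, so $\Theta_k(f)\geq\tau$. Let $d\geq3$. By \eqref{denominator}, the components of $\{\lambda_f<\tau/2\}$ have masses in $\frac1d\Z$. So if $\Gamma_k(\tau/2)\neq0$, then $\Theta_k(f)\geq\tau/(2d)$.

Suppose that $\Gamma_k(\tau/2)=0$. Choose components $B_1,B_2$ of $\{\lambda_f<\tau/2\}$ in distinct components of $\{\lambda_f<\tau\}$, with $\mu_f(B_1)\leq\mu_f(B_2)$. The numbers $k_i=k\mu_f(B_i)$ are integers with $0<k_1<d/2$ and $0<k_2<d$. Since $f$ has $d-1$ critical points, Lemma \ref{RH} shows that $f^{-1}(B_1\cup B_2)$ has at least $d+1-4d\Lambda/\tau$ components.

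By \eqref{mass}, a component $U$ over $B_i$ has $k\mu_f(U)=k_ie_U/d$. This can be an integer only if $e_U\geq3$ when $i=1$, and only if $e_U\geq2$ when $i=2$. It is therefore an integer for at most $d/3+d/2$ components. Each of the others contributes at least $1/d$ to $\Gamma_k(\tau/(2d))$. Hence $\Gamma_k(\tau/(2d))\geq1/6-4\Lambda/\tau$, and \eqref{theta} follows.

(2) Let $l\geq1$ be minimal with $d_f^l\geq k$, and put $T=(2d_f)^l\leq2dk^2\leq2d^7$. If $\tau\leq T\Lambda$, then the right side of \eqref{theta} is not positive. So assume $\tau>T\Lambda$.

Let $\nu(t)$ be the number of components of $\{\lambda_f<t\}$. For $t=\tau/(2d_f)^i$ with $0\leq i<l$, apply Lemma \ref{RH} with $t'=t/2$ to one disk $B$ in each of these components. The error term is less than $1$, so it may be dropped. Summing, we get
$$\nu(t/(2d_f))-1\geq d_f\,(\nu(t)-1).$$
As $\nu(\tau)\geq2$, it follows that $\nu(\tau/T)>k$. So some component $U$ of $\{\lambda_f<\tau/T\}$ has $0<k\mu_f(U)<1$. By \eqref{denominator}, its mass has denominator at most $dT$. Therefore $\Theta_k(f)\geq\tau/(dT^2)\geq\tau/(4d^{15})$.
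\end{proof}

\subsection{Controlling leading coefficients}
We now show that non-integral masses force leading coefficients to be small.

\begin{prop}\label{leading}
Let $Q\in\C_v[z]$ have degree $q$ and leading coefficient $b_Q$. Fix $\eta\geq0$ and a real number $C$, and put
$$u=\log|Q|-q(\lambda_f-a_f)-C,\qquad Y=\int u^+\,d\mu_{f,\eta}.$$
Then $\log|b_Q|\leq C+Y$. Moreover, for every $s>\eta$,
$$\log|b_Q|\leq C+2Y-\tfrac12(s-\eta)\,\Gamma_q(s).$$
\end{prop}

\begin{proof}
Write $\mu_t=\mu_{f,t}$. For $t\geq\eta$, we apply \eqref{potential} at the roots of $Q$, and \eqref{monotone} to $u^+$, to get
\begin{equation}\label{means}
\log|b_Q|-C\leq\int u\,d\mu_t\qquad\text{and}\qquad\int u^+\,d\mu_t\leq Y.
\end{equation}
This proves the first claim.

For a component $U$ of $\{\lambda_f<s\}$, let $Z(U)$ be the number of roots of $Q$ in $U$. The numbers $Z(U)-q\mu_f(U)$ have sum at most $0$, and their absolute values have sum at least $\Gamma_q(s)$. So the union $V$ of the components for which this number is negative satisfies
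\begin{equation}\label{deficit}
Z(V)-q\mu_f(V)\leq-\tfrac12\Gamma_q(s).
\end{equation}

Let $\eta<t<s$. Consider the function equal to $\max\{\lambda_f,t\}-\max\{\lambda_f,\eta\}$ on $V$ and to $0$ elsewhere. It has compact support in $V$, and its Laplacian is the restriction of $\mu_t-\mu_\eta$ to $V$. Hence this restriction has mass zero, and the function is its logarithmic potential. The same argument with $0$ in place of $\eta$ shows that $\mu_t(V)=\mu_\eta(V)=\mu_f(V)$. The function is at most $t-\eta$, so evaluating it at the roots of $Q$ gives
$$\int_Vu\,d\mu_t-\int_Vu\,d\mu_\eta\leq(t-\eta)\big(Z(V)-q\mu_f(V)\big).$$
With \eqref{means} and \eqref{deficit}, we obtain
$$\log|b_Q|-C\leq\int_Vu\,d\mu_t+Y\leq2Y-\tfrac12(t-\eta)\Gamma_q(s).$$
Now let $t\to s$.
\end{proof}

\section{Lower bound on the energy pairing}\label{lowersection}

In this section we prove Theorem \ref{lower}. We deduce it from a statement that also covers unequal degrees.

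\begin{theorem}\label{general lower}
Let $f,g\in\Qbar[z]$ have degrees between $2$ and $d$, and order of contact $k<\infty$. Suppose that \eqref{theta} holds for $f$ and for $g$, at every place, with a constant $\gamma>0$. Let $D_f$ and $D_g$ be powers of $d_f$ and $d_g$, let $n$ be a common multiple of them, and put $D=\min\{D_f,D_g\}$. If
$$D\geq\frac{4k+2}{\gamma}\qquad\text{and}\qquad\sigma:=6+\log\frac nD\leq\frac1{4\gamma},$$
then
$$\<f,g\>\geq\frac{\gamma\,(H(f,g)+3)}{260\,n}.$$
\end{theorem}

\subsection{Proof of Theorem \ref{general lower}}
The hypotheses imply that $\gamma\leq1/24$ and $k<D/2$. For $h\in\{f,g\}$, write $D_h=d_h^m$ and define the monic polynomial $P_h=\alpha_h^{-D_h}\cdot(A_h\circ h^m)$.

Fix a place $v$. Put $j=16$ if $v$ is archimedean and $j=1$ otherwise, and set
$$\tau=\max\{\tau_f,\tau_g\},\qquad\eta=\frac{\tau+\iota\sigma}{D},\qquad E^*=\max\{E_{f,g}(0),E_{g,f}(0)\}.$$
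By \eqref{contact} and \eqref{root}, the polynomial
$$Q=P_f^{\,jn/D_f}-P_g^{\,jn/D_g}$$
has degree $q=jn-k$ and leading coefficient $jnb$. Lemma \ref{distortion}(1), applied with $t=D_h\max\{\lambda_h(z),\eta\}$, gives
$$\log|P_h|\leq D_h\big(\max\{\lambda_h,\eta\}-a_h\big)+2\iota e^{-\sigma}.$$
Since $32(n/D)e^{-\sigma}=32e^{-6}<0.08$, it follows that
\begin{equation}\label{Qbound}
\log|Q|\leq jn\max_{h\in\{f,g\}}\big(\max\{\lambda_h,\eta\}-a_h\big)+\iota(\log2+0.08).
\end{equation}

Suppose first that $\tau=\tau_f$. We apply Proposition \ref{leading} with
$$C=k(\eta-a_f)+\iota(\log2+0.08).$$
On the support of $\mu_{f,\eta}$, the bound \eqref{Qbound} gives $u\leq jn\big((\lambda_g-\eta)^++(a_f-a_g)^+\big)$. By \eqref{Efacts} and the monotonicity of $E_{f,g}$,
$$Y\leq jn\big(E_{f,g}(0)+(a_f-a_g)^+\big)=jnE^*.$$
As $\eta\geq\tau_f/D_f$, we see from \eqref{denominator} that $\Gamma_q(s)=\Gamma_k(s)$ for all $s>\eta$. We use the second claim of Proposition \ref{leading} for $s>\eta$ and the first for $s\leq\eta$. For every $s>0$, this yields
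$$\log|jnb|\leq C+2jnE^*+\tfrac12\eta-\tfrac12s\min\{1,\Gamma_k(s)\}.$$
Our hypotheses give $(k+\frac12)\eta\leq\gamma\tau/4+\iota/16$. Optimizing over $s$ and using \eqref{theta}, we get
$$\log|nb|+ka_f+\iota\left(\log8-0.08-\tfrac1{16}\right)+\frac{\gamma\tau}4-\frac\Lambda d\leq32nE^*.$$

If $\tau=\tau_g$, then the same holds with $a_g$ in place of $a_f$, and $a_f\leq a_g+E^*$ by \eqref{Efacts}. So at every place,
\begin{equation}\label{localmain}
\log|nb|+ka_f+1.93\,\iota+\frac{\gamma\tau}4-\frac\Lambda d\leq(32n+k)E^*.
\end{equation}

Now multiply \eqref{localmain} by $r_v$ and sum over $v$. The first two terms disappear by the product formula. The terms $E^*$ sum to at most $2\<f,g\>$, since $\<f,g\>=\<g,f\>$ by \eqref{Efacts}. The terms $\Lambda$ sum to $\log\operatorname{lcm}(1,\dots,d)$, which is less than $1.04\,d$ \cite[Theorem 12]{RS}. Thus
$$0.89+\frac\gamma4H(f,g)\leq65\,n\,\<f,g\>,$$
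and the theorem follows. \qed

\subsection{Proof of Theorem \ref{lower}}
By Proposition \ref{nonintegral}(1), we may take $\gamma=1/(12d)$. Let $D_f=D_g=n$ be the least power of $d$ which is at least $24d(2k+1)$. Then $\sigma=6\leq1/(4\gamma)$ and $n\leq72kd^2$. Theorem \ref{general lower} gives the result, because $260\cdot12\cdot72<250000$. \qed

\section{Quantitative equidistribution}\label{QE}

In this section we prove Theorem \ref{upper}. We start with a local statement, which will be used again for quadratic polynomials.

\subsection{Points near both Julia sets}
Fix a place $v$. For a signed measure $\rho$, write $I(\rho)=-\iint\log|z-w|\,d\rho\,d\rho$. If $\rho$ has total mass $0$ and a continuous potential on the projective line, then $I(\rho)\geq0$ \cite{FRL}.

\begin{lemma}\label{regularize}
Let $x_1,\dots,x_N\in\C_v$ be distinct. Suppose that $\lambda_f\leq t$ and $\lambda_g\leq t$ on the closed disks of radius $\eps$ about these points. Then
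$$\frac1{N^2}\sum_{i\neq l}\log|x_i-x_l|+E_{f,g}(t)+a_f\leq t+\frac{\log(1/\eps)}N.$$
\end{lemma}

\begin{proof}
Let $\rho$ be the average over $i$ of the uniform probability measures on the circles $|z-x_i|=\eps$. At a non-archimedean place these are the point masses at $\zeta_{x_i,\eps}$. Their potentials are $\log\max\{|z-x_i|,\eps\}$, so
\begin{equation}\label{selfenergy}
I(\rho)\leq-\frac1{N^2}\sum_{i\neq l}\log|x_i-x_l|+\frac{\log(1/\eps)}N.
\end{equation}

Put $F=\max\{\lambda_f,\lambda_g,t\}-t$ and $a=\max\{a_f,a_g\}$. The Laplacian of $F$ is a probability measure $\omega$ with logarithmic potential $F+t-a$. As $F$ vanishes on the support of $\rho$, the inequality $I(\rho-\omega)\geq0$ reads
$$I(\rho)\geq a-t+\int F\,d\omega.$$
By \eqref{potential} and Fubini's theorem,
$$\int F\,d\omega\geq\int(\lambda_f-t)^+\,d\omega=\int F\,d\mu_{f,t}-a+a_f=E_{f,g}(t)-a+a_f.$$
Hence $I(\rho)\geq E_{f,g}(t)+a_f-t$. Combine this with \eqref{selfenergy}.
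\end{proof}

\subsection{Proof of Theorem \ref{upper}}
Enlarge $K$ to contain $N$ common preperiodic points $x_1,\dots,x_N$. At each place put $\tau=\max\{\tau_f,\tau_g\}$. By Lemma \ref{distortion}(2), applied to each $h\in\{f,g\}$ with $m=\lceil\log N/\log d_h\rceil$, we may use Lemma \ref{regularize} with
$$t=\frac{\tau+\iota/2}N,\qquad\log(1/\eps)=\max\{a_f,a_g\}+(L-2)\tau+2L\iota.$$
By \eqref{Efacts}, we have $E_{f,g}(t)\geq E_{f,g}(0)-t$ and $\max\{a_f,a_g\}\leq a_f+E_{f,g}(0)$. Summing over all places and applying the product formula, we find
$$\<f,g\>\leq\frac{\<f,g\>+L\,H(f,g)+2L+1}N.$$
This proves the theorem. \qed

\section{Proof of Theorem \ref{main}}\label{mainproof}

Let $S(f,g)$ be the set of common preperiodic points other than $\infty$. We first bound its size when the order of contact is small, and then treat the remaining pairs.

\begin{prop}\label{small contact}
Let $f,g\in\C[z]$ have order of contact $k$.
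\begin{enumerate}
\item If $d_f=d_g=d$ and $k<d$, then $|S(f,g)|<10^7kd^4$.
\item If $2\leq d_f,d_g\leq d$ and $k\leq d^3$, then $|S(f,g)|<10^8d^{55}$.
\end{enumerate}
\end{prop}

\subsection{Proof over $\Qbar$}
For (1), suppose that $S(f,g)$ contains $N=10^7kd^4$ points. Then $\log N/\log d<29$, so $L\leq30d$. Theorems \ref{lower} and \ref{upper} give $N-1\leq7.5\cdot10^6kd^4$, a contradiction.

For (2), take $\gamma=1/(4d^{15})$, as in Proposition \ref{nonintegral}(2). Let $D_h$ be the least power of $d_h$ which is at least $20d^{18}$, and let $n=D_fD_g\leq400d^{38}$. Then $D\geq(4k+2)/\gamma$ and $\sigma\leq6+\log(20d^{19})\leq d^{15}$. By Theorem \ref{general lower},
$$\<f,g\>\geq\frac{H(f,g)+3}{416000\,d^{53}}.$$
If $S(f,g)$ contains $N=10^8d^{55}$ points, then $L\leq d(\log_2N+2)\leq70d^2$. Theorem \ref{upper} gives $N-1\leq3\cdot10^7d^{55}$, again a contradiction.

\subsection{Proof over $\C$}
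Let $x_1,\dots,x_N$ be distinct points of $S(f,g)$. Consider the $\Q$-algebra generated by the $x_i$, the coefficients of $f$ and $g$, and the inverses of the two leading coefficients, of the differences $x_i-x_l$, and of the number $b$ in \eqref{contact}. It contains all coefficients of $\Phi_f$ and $\Phi_g$. Being finitely generated, it admits a homomorphism to $\Qbar$. The images of $f$ and $g$ have the same degrees, the same order of contact, and at least $N$ common finite preperiodic points. This proves Proposition \ref{small contact}. \qed

\subsection{Pairs with large order of contact}
After conjugating both maps by one affine map, we assume that $f$ is monic and centered.

\begin{lemma}\label{commute}
Suppose that $f(\zeta z)=\zeta^{d_f}f(z)$ and $f\circ g=\zeta\cdot(g\circ f)$ for some $\zeta\in\C^*$. Then $\Preper(f)=\Preper(g)$ or $S(f,g)=\{0\}$.
\end{lemma}

\begin{proof}
If $f=z^{d_f}$, then comparing the second highest terms in $g(z)^{d_f}=\zeta g(z^{d_f})$ shows that $g$ is a monomial $\beta z^{d_g}$. The first alternative holds if $\beta$ is a root of unity, and the second holds otherwise.

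If $f\neq z^{d_f}$, then $\zeta$ is a root of unity. By induction, $f^m\circ g=\zeta_m\cdot(g\circ f^m)$ with $\zeta_{m+1}=\zeta\zeta_m^{d_f}$. Given $x\in\Preper(f)$, choose $m$ and $p\geq1$ so that $f^{m+p}(x)=f^m(x)$ and $\zeta_{m+p}=\zeta_m$. Then $g$ maps the finite set $\{f^{m+p}=f^m\}$ into itself, so $x\in\Preper(g)$. The two sets thus have infinite intersection, and they are equal by \cite{BD}.
\end{proof}

\medskip\noindent{\bf Equal degrees.}
By Proposition \ref{small contact}(1), we may assume that $g=A\circ f$ with $A$ affine. Put $g_1=f\circ A$. Since $f\circ g=g_1\circ f$, we have
\begin{equation}\label{descent}
S(f,g)=f^{-1}(S(f,g_1)).
\end{equation}
If $k(f,g_1)<d$, this gives $|S(f,g)|<10^7d^6$.

Otherwise $f\circ A=A_1\circ f$ with $A_1$ affine. Comparing the two top coefficients shows that $A(z)=\beta z$ and $A_1(z)=\beta^dz+\beta'$. If $\beta'=0$, then Lemma \ref{commute} applies with $\zeta=\beta^{d-1}$. If $\beta'\neq0$, then $g_2=f\circ A_1$ is not centered, so $k(f,g_2)=1$. Using \eqref{descent} twice, we get
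$$|S(f,g)|\leq d^2\,|S(f,g_2)|<10^7d^6.$$
Adding the point $\infty$ proves the first statement of Theorem \ref{main}.

\medskip\noindent{\bf Arbitrary degrees.}
By Proposition \ref{small contact}(2), we may assume that $k>d^3$. If $k=\infty$, the terms $O(z^{-k})$ below vanish. Write $\Phi=\Phi_f=z+O(1/z)$, and note that $f$ is the polynomial part of $\Phi\circ f=\Phi^{d_f}$. If $\beta$ is the leading coefficient of $g$, then $\Phi\circ g=\beta\,\Phi^{d_g}(1+O(z^{-k}))$. With $\zeta=\beta^{d_f-1}$, it follows that
$$\Phi\circ f\circ g=\zeta\cdot(\Phi\circ g\circ f)\,(1+O(z^{-k})).$$
As $k>d_fd_g$, taking polynomial parts gives $f\circ g=\zeta\cdot(g\circ f)$. Substitute this back, with $w=g(f(z))$. We see that $\Phi(\zeta w)/(\zeta\Phi(w))-1$ vanishes at $w=\infty$ to order at least $k/(d_fd_g)>d_f$. The polynomial parts of $\Phi(\zeta w)^{d_f}$ and $\zeta^{d_f}\Phi(w)^{d_f}$ therefore agree; that is, $f(\zeta w)=\zeta^{d_f}f(w)$. Lemma \ref{commute} completes the proof of Theorem \ref{main}. \qed

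\section{Bounds for quadratic polynomials}\label{quadsection}

In this section we prove Theorem \ref{quadratic}. Put $\delta=c_1-c_2$ and
$$f(z)=(z+c_1)^2,\qquad g(z)=(z+c_2)^2.$$
These maps are conjugate to $f_{c_1}$ and $f_{c_2}$ by the translations $y=z+c_i$. Also, $x$ is preperiodic for both $f_{c_1}$ and $f_{c_2}$ exactly when $x^2$ is preperiodic for both $f$ and $g$. Hence
\begin{equation}\label{square}
|\Preper(f_{c_1})\cap\Preper(f_{c_2})|\leq2\,|S(f,g)|+1.
\end{equation}
Given distinct points $z_1,\dots,z_M\in S(f,g)$, let $V=\prod_{i<l}(z_i-z_l)$. We will apply the product formula to $V\delta^\kappa$ for a suitable $\kappa$. Let $\Delta(M)$ be the total number of ones in the binary expansions of $0,1,\dots,M-1$. In particular, $\Delta(9)=13$ and $\Delta(480)=2096$.

\subsection{Non-archimedean bounds}

\begin{prop}\label{quad nonarch}
Let $|\cdot|$ be a non-archimedean absolute value on a field containing $c_1$, $c_2$, and the $z_i$. Put $\theta=1/|2|$ and $R=\max\{1,|4c_1|,|4c_2|\}^{1/2}$. If $(M,\kappa)=(480,7200)$ or $(9,18)$, then
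$$|V\delta^\kappa|\leq\theta^{\kappa+\Delta(M)}.$$
If $R>\theta$, then $|V\delta^\kappa|<1$.
\end{prop}

\begin{proof}
We may assume that the field is algebraically closed and that $|c_1|\geq|c_2|$. Let $\mathcal K_i$ be the set of points with bounded orbit under $f_{c_i}$, and let $\beta_i$ be a fixed point. Then $|2\beta_i|\leq R$ and $f_{c_i}(\beta_i+w)-\beta_i=w^2+2\beta_iw$. So $\mathcal K_i$ lies in the closed disk of radius $R$ about $\beta_i$.

Let $z$ be one of our points. As $z+c_i-\beta_i=z-\beta_i^2$, the difference $w=\beta_1-\beta_2$ satisfies $|w^2+2\beta_2w|=|\beta_1^2-\beta_2^2|\leq R$. Thus $|w|\leq R$, and the two disks coincide. Put $y=z+c_1$, $y_l=f_{c_1}^l(y)$, $y'_l=f_{c_2}^l(y-\delta)$, and $q_l=y_l-y_l'$. Then
\begin{equation}\label{recursion}
q_0=\delta,\qquad q_{l+1}=q_l(y_l+y_l')+\delta,\qquad|q_l|\leq R.
\end{equation}

Products of distinct polynomials $f_{c_1}^l-\beta_1$, for $l\geq0$, provide a monic polynomial in each degree, with one factor for each binary digit equal to $1$. Use these as the rows of the Vandermonde determinant. For any $N$ points $w_i\in\mathcal K_1$, we get
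\begin{equation}\label{digits}
\prod_{i<l}|w_i-w_l|\leq R^{\Delta(N)}.
\end{equation}
Since $|\delta|\leq R$, this proves the proposition when $R\leq\theta$.

Assume that $R>\theta$. For $w\in\mathcal K_1$ we have $|f_{c_1}(w)|\leq\theta R<\theta^2R^2=|c_1|$, so $|2w|=R$. For $w,\tilde w\in\mathcal K_1$, the larger of the numbers $|w\pm\tilde w|$ is then $R$, and their product is at most $R$. So $\mathcal K_1$ consists of two halves at distance $R$. Each half has diameter at most $1$, and on each half $f_{c_1}$ multiplies distances by $R$. In particular, a distance less than $1$ in $\mathcal K_1$ is at most $1/R$.

If $N$ points of $\mathcal K_1$ have mutual distances at most $R^{1-l}$, with $l=1$ or $2$, we can apply \eqref{digits} to their images under $f_{c_1}^l$. This lowers the exponent in \eqref{digits} to $\Delta(N)-l\binom N2$.

We have $q_1=\delta(2y-\delta+1)$. If $|\delta|<R$, then $|q_1|=R|\delta|$, and so $|\delta|\leq1$. This leaves three cases.

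\medskip
{\bf Case 1.} Suppose $|\delta|=R$. Then $|2y-\delta+1|\leq1$ for each of our points. Their mutual distances are at most $\theta<R$, so they all lie in one half. Hence $\log_R|V\delta^\kappa|\leq\Delta(M)-\binom M2+\kappa<0$.

\medskip
{\bf Case 2.} Suppose $|\delta|=1$. Then $|q_1|=R$, and \eqref{recursion} gives $|y_1+y_1'|\leq1$. For two of our points $y$ and $\tilde y$, the values of $y_1+y_1'$ differ by $2(y-\tilde y)(y+\tilde y-\delta)$. If they lie in the same half, then $|y-\tilde y|\leq\theta/R<1$, and so $|y-\tilde y|\leq1/R$. With $M_1$ and $M_2$ points in the two halves, we find
\begin{align*}
\log_R|V\delta^\kappa|&\leq M_1M_2+\sum_{i=1,2}\big(\Delta(M_i)-M_i(M_i-1)\big)\\
&=3M_1M_2-M(M-1)+\Delta(M_1)+\Delta(M_2).
\end{align*}
For $M=480$, this is at most $2\Delta(M)+M-M^2/4<0$. For $M=9$, its largest value is $-3$, attained at $\{M_1,M_2\}=\{4,5\}$.

\medskip
{\bf Case 3.} Suppose $|\delta|<1$. Then $|y_1+y_1'|=|2y_1-q_1|=R$, so $R^2|\delta|=|q_2-\delta|\leq R$. Hence $\log_R|V\delta^\kappa|\leq\Delta(M)-\kappa<0$.
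\end{proof}

\subsection{Archimedean bounds}

\begin{prop}\label{quad arch}
If $(M,\kappa)=(480,7200)$, then at every archimedean place
$$|V\delta^\kappa|<2^{-\kappa-\Delta(M)}.$$
\end{prop}

Assume that $|c_1|\geq|c_2|$. Put $r=\max\{2,|c_1|\}$ and $\ell=\frac12\log r$, and let $R\geq2$ solve $R^2=R+r$. For $|c|\leq r$, the filled Julia set of $f_c$ lies in $\{|y|\leq R\}$. Write $\lambda_c$ for the escape rate of $f_c$. The following replaces Lemma \ref{distortion}.

\begin{lemma}\label{quad distortion}
Let $|c|\leq r$.
\begin{enumerate}
\item If $\lambda_c(y)\leq\log w$, then $|y|\leq w+r/(2w)$.
\item If $r>2$, then $\tau_f\geq\frac12\log(r-1)$.
\item If $\lambda_c(x)=0$ and $|y-x|\leq(2R)^{-8}$, then $\lambda_c(y)\leq\frac1{512}\log(4R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $|y|\geq w_1+r/(2w_1)$ for some $w_1>w$. As $r\geq2$, this implies $|f_c(y)|\geq w_1^2+r/(2w_1^2)$. Iterating gives $\lambda_c(y)\geq\log w_1$, a contradiction.

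(2) We have $2\tau_f=\lambda_{c_1}(c_1)$. Apply (1) with $y=c_1$, noting that $w+r/(2w)<r$ for $w=r-1$.

(3) The distances $\rho_i=|f_c^i(y)-f_c^i(x)|$ satisfy $\rho_{i+1}\leq2R\rho_i(1+\rho_i/(2R))$. Since $1.1\sum_{i=0}^74^{i-9}<\log1.1$, induction gives $\rho_i\leq1.1\,(2R)^{i-8}$ for $i\leq8$. Hence
$$|f_c^9(y)|\leq R+1.1\,(2R+1.1)\leq3.81R.$$
The function $F(w)=|w|^2+1.3r$ satisfies $F\circ f_c\leq F^2$, so $\lambda_c\leq\frac12\log F$. As $r\leq R^2$, we get $\lambda_c(f_c^9(y))\leq\log(4R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quad arch}]
Here $a_f=a_g=0$. Put $t=\frac1{512}\log(4R)$ and $E=E_{f,g}(t)$. We apply Lemma \ref{regularize} with $\eps=(2R)^{-8}$ and multiply by $16$. Since $\kappa=M^2/32$, the result is
$$\frac1\kappa\log|V|+16E\leq\frac1{32}\log(4R)+\frac4{15}\log(2R).$$
We have $\left(\frac{2096}{7200}+\frac1{32}\right)\log2<0.2235$ and $\frac1{32}+\frac4{15}<0.298$. It therefore suffices to prove that
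\begin{equation}\label{goal}
16E-\log|2\delta|\geq0.2235+0.298\log(2R).
\end{equation}

For $D=2^m$, the polynomial $Q(z)=f_{c_1}^m(z+c_1)-f_{c_2}^m(z+c_2)$ has degree $D-1$ and leading coefficient $D\delta$. Let $(D,\xi)$ be $(16,4)$ or $(8,2)$, and put $\eta=(\ell+\log\xi)/D$. In both cases $\eta\geq t$, because $R\leq r$. On $\{\lambda_f=\eta\}$, Lemma \ref{quad distortion}(1) gives
$$\log|Q|\leq\log(2+\xi^{-2})+D\max\{\lambda_g,\eta\}.$$
So Proposition \ref{leading} applies with $C=\log(2+\xi^{-2})+\eta$ and $Y\leq D\,E_{f,g}(\eta)\leq DE$.

\medskip
{\bf Case 1.} Suppose $r\leq81$, so that $\ell<2.2$ and $\log(2R)<2.95$. Take $(D,\xi)=(16,4)$. The first claim of Proposition \ref{leading} gives
$$16E-\log|2\delta|\geq\log\frac{128}{33}-\frac{\ell+\log4}{16}>1.13.$$
The right side of \eqref{goal} is less than $1.11$.

\medskip
{\bf Case 2.} Suppose $r>81$, so that $\ell>2.19$ and $\log(2R)<\ell+0.75$. Take $(D,\xi)=(8,2)$. By Lemma \ref{quad distortion}(2), we have $\tau_f>\ell-0.01>\eta$. The set $\{\lambda_f<\tau_f\}$ has two components of mass $1/2$, so $\Gamma_7(\tau_f)=1$. The second claim of Proposition \ref{leading} gives
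$$16E-\log|2\delta|\geq\log\frac{16}9-\frac3{16}(\ell+\log2)+\frac{\tau_f}2>0.44+\frac5{16}\ell.$$
The right side of \eqref{goal} is less than $0.447+0.298\,\ell$, which is smaller because $\ell>2.19$.
\end{proof}

\subsection{Proof of Theorem \ref{quadratic}}
Let $c_1$ and $c_2$ be algebraic, and suppose that $S(f,g)$ contains $480$ points. These are algebraic. By Proposition \ref{quad nonarch}, the non-archimedean places contribute at most $(\kappa+\Delta(M))\log2$ to $\sum_vr_v\log|V\delta^\kappa|_v$. By Proposition \ref{quad arch}, the whole sum is then negative. This contradicts the product formula. So $|S(f,g)|\leq479$, and \eqref{square} gives the bound $959$.

Now let $c_1$ or $c_2$ be transcendental, and suppose that $S(f,g)$ contains $9$ points. The field $\Qbar(c_1,c_2,z_1,\dots,z_9)$ is the function field of a normal projective variety over $\Qbar$. Its prime divisors define non-archimedean absolute values which satisfy a product formula and have $\theta=1$. Proposition \ref{quad nonarch} gives $|V\delta^{18}|\leq1$ for all of them, with strict inequality at a pole of $c_1$ or $c_2$. This is again a contradiction. So $|S(f,g)|\leq8$, and \eqref{square} gives the bound $17$. \qed

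\end{document}
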